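\documentclass[11pt,leqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,url}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\li}{li}
\DeclareMathOperator{\meas}{meas}

\title{Mertens sums and prime number races without linear independence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the error terms in Mertens' theorems, in the prime number theorem and in prime number races. We assume GRH, but nothing about linear relations among the zeros. With a standard smooth cutoff, each error term is shown to have an absolutely continuous limiting distribution. Hence the logarithmic densities of Rubinstein and Sarnak exist for every race smoothed in this way, and ties have density zero. We deduce that the unsmoothed error terms have their expected order of magnitude on almost every interval $[(1-\delta)x,x]$, for every fixed $\delta$. The main tool is a lower bound for weighted sums over zeros, which comes from the fact that multiplicities are integers. The existence of the densities for the sharp cutoff remains open.
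\end{abstract}

\maketitle

\section{Introduction}

The theorems published by Mertens \cite{Mertens} in 1874 concern the quantities
\begin{align*}
\Delta_1(x)&=\sum_{p\le x}\frac1p-\log\log x-M, &
\Delta_2(x)&=\sum_{p\le x}\frac{\log p}{p}-\log x+M',\\
\Delta_3(x)&=\sum_{n\le x}\frac{\Lambda(n)}{n}-\log x+\gamma_0, &
\Delta_4(x)&=e^{-\gamma_0}\prod_{p\le x}\frac{p}{p-1}-\log x .
\end{align*}
Here $\gamma_0$ is Euler's constant, and $M,M'$ are the constants for which $\Delta_1,\Delta_2$ tend to $0$. We treat these together with
\[
\Delta_5(x)=\psi(x)-x,\qquad \Delta_6(x)=\pi(x)-\li(x),\qquad \Delta_7(x)=\pi(x;q,a)-\pi(x;q,b),
\]
where $a,b$ are distinct reduced classes modulo $q$. In the first six cases we put $q=1$.

Broadbent, Fiori, Kadiri, Ng and Wilk \cite{BFKNW} give explicit upper bounds for $\Delta_1,\dots,\Delta_4$ and discuss their true size. In their computations $\Delta_1$ and $\Delta_2$ are always positive, although $\Delta_1$ is known to change sign infinitely often \cite{Robin}. How large are these error terms for a typical $x$? Is there a definite proportion of $x$ for which they are positive? The known answers, which go back to Rubinstein and Sarnak \cite{RS}, use the generalized Riemann hypothesis (GRH) together with some form of the hypothesis (LI) that the non-negative ordinates of the zeros are linearly independent over $\mathbb Q$. Our aim is to do without the second hypothesis.

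Throughout, $\Delta$ is one of $\Delta_1,\dots,\Delta_7$. Its normalization is $E(x)=N(x)\Delta(x)$, where $N(x)$ and an exponent $\sigma$ are as follows.
\begin{center}
\begin{tabular}{|c|ccccc|}
\hline
$\Delta$ & $\Delta_1$ & $\Delta_2,\Delta_3,\Delta_4$ & $\Delta_5$ & $\Delta_6$ & $\Delta_7$\\ \hline
$N(x)$ & $\sqrt x\log x$ & $\sqrt x$ & $1/\sqrt x$ & $(\log x)/\sqrt x$ & $\varphi(q)(\log x)/\sqrt x$\\
$\sigma$ & $1$ & $1$ & $0$ & $0$ & $0$\\ \hline
\end{tabular}
\end{center}
For $\gamma\in\R$ let $m_\chi(\gamma)$ be the order of vanishing of $L(s,\chi)$ at $\frac12+i\gamma$. In the first six cases let $m(\gamma)$ be the order of vanishing of $\zeta(s)$ there. For $\Delta_7$ let
\[
m(\gamma)=\sum_{\chi\bmod q}\big(\overline\chi(a)-\overline\chi(b)\big)m_\chi(\gamma).
\]
In all cases $m(-\gamma)=\overline{m(\gamma)}$. Write $\|f\|=\limsup_{U\to\infty}U^{-1}\int_1^U|f(u)|\,du$. We use the following known form of the explicit formula.

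\begin{theorem}\label{known}
Assume GRH. There is a real constant $b_0$ such that the sums
\[
\Sigma_X(u)=b_0-\sum_{0<|\gamma|\le X}\frac{m(\gamma)e^{i\gamma u}}{\frac12-\sigma+i\gamma}
\]
satisfy $\|E(e^u)-\Sigma_X(u)\|\to0$ as $X\to\infty$.
\end{theorem}

For $\Delta_5,\Delta_6,\Delta_7$ this holds even in mean square; see \cite[Section 2]{RS} and \cite{ANS}. The other cases reduce to $\Delta_5$ by partial summation, as in \cite[Sections 2, 4 and 5]{BFKNW} and \cite{Lamzouri}. Indeed, if $E_i$ is the normalization of $\Delta_i$, then on RH
\[
E_3(x)=E_5(x)-\sum_\rho\frac{x^{\rho-1/2}}{\rho(\rho-1)}+o(1),\qquad E_i(x)=E_3(x)+1+o(1)\quad(i=1,2,4).
\]

\noindent{\bf Remark.} In November 2026 Alp\"oge \cite{Alpoge} announced a proof of GRH for Dirichlet $L$-functions, with a formal verification. Granting it, all the results below are unconditional. We keep GRH in the statements to show where it is used.

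\subsection{Main Theorems}

We first specify the cutoffs.

\begin{definition}\label{adm}
A smooth function $W:(0,\infty)\to\R$ is \emph{admissible} if $W(y)=0$ for $y\ge1$ and $K(v)=W(e^{-v})$ has the following two properties.
\begin{itemize}
\item[(a)] For small $v>0$ we have $K(v)=e^{-\alpha/v}g(v)$, where $\alpha>0$, $g$ is holomorphic near $0$, and $g(0)\ne0$.
\item[(b)] For some $s\in[1,2)$ and every $v_0>0$ there is a $C$ such that $|K^{(j)}(v)|\le C^jj!^{\,s}e^{-v}$ for all $j\ge1$ and $v\ge v_0$.
\end{itemize}
\end{definition}

By Cauchy's estimates, the usual bump function $\exp(-y^2/(1-y^2))$, $0<y<1$, is admissible. So is $\exp(-\ep y/(1-y))$ for every $\ep>0$, and this tends to the sharp cutoff as $\ep\to0$. Put
\[
\Delta_W(x)=\int_0^{\log(x/2)}K'(v)\Delta(xe^{-v})\,dv,\qquad E_W(x)=N(x)\Delta_W(x).
\]
This averaging turns a sum $\sum_{p\le x}f(p)$ into $\sum_{p\le x}f(p)W(p/x)$.

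\begin{theorem}[Smoothed error terms]\label{main}
Assume GRH, and let $W$ be admissible.
\begin{itemize}
\item[(i)] $E_W$ has a limiting logarithmic distribution, and this distribution is absolutely continuous.
\item[(ii)] The sets $\{x:\Delta_W(x)>0\}$ and $\{x:\Delta_W(x)<0\}$ have logarithmic densities, whose sum is $1$. If $f(x)\to0$, then $\{x:|E_W(x)|\le f(x)\}$ has logarithmic density $0$.
\end{itemize}
\end{theorem}

\begin{theorem}[Prime number races]\label{races}
Assume GRH, let $W$ be admissible, and put $\pi_W(x;q,a)=\sum_{p\equiv a\,(q)}W(p/x)$. For every $q\ge 3$ and all distinct reduced classes $a_1,\dots,a_r$ modulo $q$, the set
\[
\{x:\ \pi_W(x;q,a_1)>\pi_W(x;q,a_2)>\dots>\pi_W(x;q,a_r)\}
\]
has a logarithmic density. The densities of the $r!$ orderings add up to $1$.
\end{theorem}

The next theorem concerns the error terms themselves, with no smoothing.

\begin{theorem}[Size of the unsmoothed error terms]\label{size}
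Assume GRH. For every $\delta\in(0,1)$ and $\ep>0$ there are $c_1,c_2>0$ such that
\[
\frac{c_1}{N(x)}\le\min_{\kappa\in\R}\frac1{\delta x}\int_{(1-\delta)x}^x|\Delta(y)-\kappa|\,dy\le\frac1{\delta x}\int_{(1-\delta)x}^x|\Delta(y)|\,dy\le\frac{c_2}{N(x)}
\]
for all $x$ outside a set of upper logarithmic density at most $\ep$.
\end{theorem}

\noindent{\bf Remarks on Theorems \ref{main}, \ref{races} and \ref{size}.}
\begin{enumerate}
\item[1.] The zeros may be multiple, may be shared by different $L$-functions, and may satisfy any linear relations. This matters because it is not even known that $\zeta(s)$ has an irrational ordinate \cite[Problem 1]{HKMN}.
\item[2.] For $\sum_{p\le x}1/p$, Theorem \ref{size} says that the error and its fluctuation both have exact order $1/(\sqrt x\log x)$ on almost every interval $[(1-\delta)x,x]$, however small $\delta$ is. We obtain no explicit value of $c_1$.
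\item[3.] Pomerance asked whether ties in a race have density zero \cite[Problem 13]{HKMN}. Theorem \ref{main} (ii) gives a strong form of this for smoothed races. We do not prove it, or Theorems \ref{main} and \ref{races}, for the sharp cutoff.
\item[4.] For an analytic weight such as Chebyshev's $e^{-p/x}$, the analogue of Theorem \ref{main} is easy, since a non-zero analytic function has isolated zeros. That argument is not available for a weight which vanishes for $p>x$.
\end{enumerate}

The proofs rest on a lower bound for weighted sums over zeros. Let $\Gamma\subset\R$ be the additive group generated by $1$, $\sqrt2$ and the ordinates of the non-trivial zeros of the $L$-functions modulo $q$. Let $G$ be the compact group of all homomorphisms $\omega$ from $\Gamma$ to the unit circle, and let $\PP$ be its Haar probability measure. The values $\omega(\gamma)$ are random phases which obey exactly the relations obeyed by the ordinates. Let $\Psi_n(y)=(4y(1-y))^n$ for $0\le y\le1$ and $\Psi_n(y)=0$ otherwise, and put
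\begin{equation}\label{defS}
S_{T,n}(\omega,t)=\sum_\gamma m(\gamma)\,\omega(\gamma)\,\Psi_n\Big(\frac{t-\gamma}{T}\Big).
\end{equation}

\begin{theorem}\label{zerosum}
Assume GRH. There are an unbounded set $\mathcal T\subset[2,\infty)$ and a constant $C$ such that, for all $T\in\mathcal T$, all integers $n\ge1$ and all $\ep\in(0,1)$,
\[
\PP\Big(\max_{2T\le t\le4T}|S_{T,n}(\omega,t)|\le\ep\Big)\le\frac{n+C\log T}{\log(1/\ep)} .
\]
\end{theorem}

The idea is that of the P\'olya--Carlson theorem on power series with integer coefficients \cite{Carlson,Polya}. A determinant formed from the numbers $m(\gamma)$ is an algebraic integer, so it cannot be very small unless it vanishes. If all such determinants vanished, then by Kronecker's argument the zeros would satisfy a linear recurrence, and the primes forbid this. Since $\Gamma$ is dense in $\R$, we take the determinants over F\o lner sets, as in the approximation of $L^2$-invariants by L\"uck \cite{Luck} and Dodziuk and Mathai \cite{DM}.

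\subsection{Expectations for the size of the error terms}

Montgomery's conjecture, and its analogues stated in \cite[Section 1.2]{BFKNW}, predict that the extreme values of $E_1,E_2,E_3,E_5$ are about $\pm(\log\log\log x)^2/2\pi$. For typical $x$ one expects $|E(x)|$ to be of order $1$. The upper bound follows from Theorem \ref{known}. The lower bound amounts to saying that the limiting distribution of $E$ has no atom at $0$. The same possible atom is what obstructs the proof that $\{x:\Delta(x)>0\}$ has a logarithmic density.

\subsection{Comparison with historical results}

The existence of limiting distributions needs only GRH \cite{Wintner,RS,ANS}; see also \cite{KR} for related results in the Selberg class. The table lists what has been assumed, in addition to GRH, to prove that the densities exist.
\begin{center}
\begin{tabular}{|l|l|l|}
\hline
Author & Cutoff & Hypothesis on the ordinates\\ \hline
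Rubinstein and Sarnak (1994) \cite{RS} & sharp & LI\\
Lamzouri (2016) \cite{Lamzouri}, for $\Delta_4$ & sharp & LI\\
Martin and Ng (2020) \cite{MN}, for $r=2$ & sharp & three are independent of all the others\\
Devin (2020) \cite{Devin1,Devin2} & sharp & a finite set is independent of the rest\\
Theorems \ref{main} and \ref{races} & admissible & none\\ \hline
\end{tabular}
\end{center}
Each of the earlier hypotheses involves all the zeros, so no finite list of ordinates can confirm it.

Theorem \ref{size} may be compared with the bound $\int_X^{2X}\Delta_5(y)^2\,dy\gg X^2$, which holds for all large $X$ \cite{BPT}. For arbitrarily small $\delta$, Theorem \ref{known} gives a lower bound of the right order for a positive proportion of $x$. We know of no earlier result for almost all $x$ without a hypothesis on the ordinates.

\subsection{Some key tools and lemmas}

We need three standard facts.

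\noindent{\it Equidistribution.} For $u\in\R$ define $e_u\in G$ by $e_u(\xi)=e^{i\xi u}$. If $\xi\in\Gamma$ is non-zero, then $\omega(\xi)$ has mean zero on $G$ and $e^{i\xi u}$ has mean zero on $\R$. By the Stone--Weierstrass theorem, every continuous $f$ on $G$ therefore satisfies
\begin{equation}\label{KW}
\lim_{U\to\infty}\frac1U\int_0^Uf(e_u)\,du=\int_Gf\,d\PP .
\end{equation}

\noindent{\it Integrality.} Each $m(\gamma)$ is an algebraic integer in the field $\mathbb Q(e^{2\pi i/\varphi(q)})$, whose degree we call $d$. By the usual count of zeros, every automorphism $\tau$ of this field satisfies
\begin{equation}\label{count}
\sum_{|\gamma|\le T}|\tau m(\gamma)|\ll T\log T\qquad(T\ge2).
\end{equation}

\noindent{\it Landau's formula.} On GRH, for a fixed prime $p\nmid q$,
\[
\sum_{0<\gamma\le T}m_\chi(\gamma)p^{i\gamma}=-\frac{T}{2\pi}\frac{\chi(p)\log p}{\sqrt p}+o(T).
\]
See \cite{Landau} for $\zeta(s)$ and \cite{FSZ} for general $L$-functions. Let $\mathcal P$ be the set of all primes in the first six cases, and the set of primes $p\equiv a\pmod q$ for $\Delta_7$. By orthogonality,
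\begin{equation}\label{landau}
\sum_{0<\gamma\le T}m(\gamma)p^{i\gamma}=-\frac{T}{2\pi}\frac{\varphi(q)\log p}{\sqrt p}+o(T)\qquad(p\in\mathcal P).
\end{equation}

\subsection{Organization of the article and notation}

Section \ref{sec2} deduces Theorem \ref{main} from Theorem \ref{zerosum}, which is proved in Section \ref{sec3}. Theorems \ref{races} and \ref{size} are proved in Section \ref{sec4}.

\noindent{\it Notation.} GRH is assumed from now on. The letters $c$ and $C$ denote positive constants that depend only on $\Delta$ and $W$ and may change at each occurrence. The logarithmic density of a set $\mathcal A$ is the limit of $U^{-1}\meas\{u\in[1,U]:e^u\in\mathcal A\}$, and the upper density is the corresponding upper limit. The limiting logarithmic distribution of $f$ is the weak limit of the law of $f(e^u)$, with $u$ uniform in $[1,U]$.

\section{Proof of Theorem \ref{main}}\label{sec2}

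Fix an admissible $W$, and put
\[
k(v)=K'(v)e^{(\sigma-1/2)v},\qquad \widehat k(t)=\int_0^\infty k(v)e^{-itv}\,dv .
\]
Then $k(v)\ll e^{-v/2}$ and $\widehat k(-t)=\overline{\widehat k(t)}$. The following lemma is proved at the end of the section.

\begin{lemma}\label{fourier}
There is an entire function $k_0$ such that
\[
e^{-C\sqrt{|z|}}\le|k_0(z)|\le e^{-c\sqrt{|z|}}\qquad(|z|\ge C,\ |\arg z|\le\pi/8),
\]
and $\widehat k(t)=k_0(t)+O(\exp(-ct^{1/s}))$ as $t\to+\infty$. Here $s<2$ is as in Definition \ref{adm}.
\end{lemma}

By this lemma and \eqref{count}, the series
\begin{equation}\label{defH}
H(\omega)=b_0\widehat k(0)-\sum_{\gamma\ne0}\frac{m(\gamma)\widehat k(\gamma)}{\frac12-\sigma+i\gamma}\,\omega(\gamma)
\end{equation}
converges absolutely. It defines a continuous real function on $G$, and $v\mapsto H(\omega e_v)$ may be differentiated termwise any number of times.

\begin{proposition}[Explicit formula]\label{explicit}
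We have $\|E_W(e^u)-H(e_u)\|=0$.
\end{proposition}

\begin{proof}
Set $E(x)=0$ for $x<2$. Since $N(x)$ is a constant multiple of $x^{\sigma-1/2}(\log x)^j$ with $j\in\{0,1\}$,
\[
E_W(e^u)=\int_0^{u-\log2}k(v)\Big(\frac u{u-v}\Big)^jE(e^{u-v})\,dv .
\]
In this range $u/(u-v)=1+O(v(1+v)/u)$. Also $\|E(e^u)\|<\infty$ by Theorem \ref{known}. Hence replacing $(u/(u-v))^j$ by $1$ changes the integral by a function $f$ with $\|f\|=0$. By Fubini's theorem,
\[
\Big\|\int_0^\infty k(v)\big(E(e^{u-v})-\Sigma_X(u-v)\big)dv\Big\|\le\|E(e^u)-\Sigma_X(u)\|\int_0^\infty|k(v)|\,dv,
\]
which tends to $0$ as $X\to\infty$. Finally, $\int_0^\infty k(v)\Sigma_X(u-v)\,dv$ is a partial sum of the series for $H(e_u)$, and these partial sums converge uniformly.
\end{proof}

Let $Z(\omega)$ be the derivative of $H(\omega e_v)$ at $v=0$. Thus
\[
Z(\omega)=\sum_\gamma m(\gamma)w(\gamma)\omega(\gamma),\qquad w(t)=\frac{-it\,\widehat k(t)}{\frac12-\sigma+it}.
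\]
The main step is the following.

\begin{proposition}\label{nonzero}
$Z(\omega)\ne0$ for almost every $\omega\in G$.
\end{proposition}

\begin{proof}
Let $\mathcal Z=\{\omega:Z(\omega)=0\}$. Fix a large number $R$; the constants $c,C$ will not depend on it. Let $T\to\infty$ through the set $\mathcal T$ of Theorem \ref{zerosum}, and put
\[
n=\lceil\sqrt T\,\rceil,\qquad \ell=Rn/T .
\]
Then $\ell\to0$. Write $h_\omega(v)=Z(\omega e_v)$.

\emph{Step 1: points of density.} Let $\mathcal Z_T$ be the set of $\omega\in\mathcal Z$ for which
\begin{equation}\label{dense}
\meas\{v\in[-\ell,\ell]:h_\omega(v)\ne0\}\le\ell/R^2 .
\end{equation}
The integral over $\mathcal Z$ of the left side equals $\int_{-\ell}^\ell\PP(\mathcal Z\setminus\mathcal Ze_{-v})\,dv$. This is $o(\ell)$, because translation is continuous in $L^1(G)$ and $e_v$ tends to the identity as $v\to0$. By Markov's inequality, $\PP(\mathcal Z_T)\to\PP(\mathcal Z)$.

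\emph{Step 2: $h_\omega$ is very small on $[-\ell,\ell]$.} By Lemma \ref{fourier} and \eqref{count}, for all $\omega$ and $v$,
\[
|h_\omega^{(n)}(v)|\le\sum_\gamma|m(\gamma)w(\gamma)||\gamma|^n\le C\sup_{t>0}t^ne^{-c\sqrt t}\le(Cn^2)^n\le(CT)^n .
\]
Let $\omega\in\mathcal Z_T$ and $|v|\le\ell$. By \eqref{dense}, the real function $h_\omega$ has $n$ distinct zeros within distance $2\ell/R^2$ of $v$. The remainder formula for Lagrange interpolation at these zeros gives
\begin{equation}\label{flat}
|h_\omega(v)|\le\frac{(CT)^n}{n!}\Big(\frac{2\ell}{R^2}\Big)^n\le\Big(\frac CR\Big)^n\qquad(\omega\in\mathcal Z_T,\ |v|\le\ell).
\end{equation}

\emph{Step 3: removal of the weight $w$.} Put $w_0(z)=-izk_0(z)/(\frac12-\sigma+iz)$. For $2T\le t\le4T$ define
\[
F_t(\xi)=\frac{\Psi_n((t-\xi)/T)}{w_0(\xi)},\qquad f_t(v)=\frac1{2\pi}\int_\R F_t(\xi)e^{-i\xi v}\,d\xi,
\]
where $F_t=0$ outside $[t-T,t]\subset[T,4T]$. By Lemma \ref{fourier}, on this interval $F_t$ is the restriction of a function that is holomorphic and bounded by $C^n$ within distance $T/10$ of the interval. Hence $|F_t^{(n)}|\le n!\,(C/T)^n$ there. As $F_t$ vanishes to order $n$ at both endpoints, we may integrate by parts $n$ times. Together with the trivial bound this gives
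\[
|f_t(v)|\le T\min\Big\{C^n,\Big(\frac{Cn}{T|v|}\Big)^n\Big\}.
\]
Since $T\ell=Rn$, it follows that
\begin{equation}\label{kernel}
\int_{|v|\le\ell}|f_t(v)|\,dv\le2RnC^n,\qquad\int_{|v|>\ell}|f_t(v)|\,dv\le4R\Big(\frac CR\Big)^n .
\end{equation}
By Fourier inversion,
\begin{equation}\label{invert}
\int_\R h_\omega(v)f_t(v)\,dv=\sum_\gamma m(\gamma)\omega(\gamma)w(\gamma)F_t(\gamma)=S_{T,n}(\omega,t)+O\big(\exp(-cT^{1/s})\big).
\end{equation}
The last step uses \eqref{count}, the bound $w(\gamma)/w_0(\gamma)-1\ll\exp(C\sqrt T-cT^{1/s})$ for $T\le\gamma\le4T$, and $1/s>1/2$.

The function $h_\omega$ is bounded uniformly in $\omega$. So \eqref{flat}, \eqref{kernel} and \eqref{invert} give a constant $C_0$, independent of $R$, such that for all $T$ large in terms of $R$,
\[
\max_{2T\le t\le4T}|S_{T,n}(\omega,t)|\le(C_0/R)^n\qquad(\omega\in\mathcal Z_T).
\]

\emph{Step 4: conclusion.} If $R>C_0$, Theorem \ref{zerosum} yields
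\[
\PP(\mathcal Z_T)\le\frac{n+C\log T}{n\log(R/C_0)} .
\]
Letting $T\to\infty$ in $\mathcal T$, we get $\PP(\mathcal Z)\le1/\log(R/C_0)$. As $R$ is arbitrarily large, $\PP(\mathcal Z)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(i) By Proposition \ref{explicit} and \eqref{KW}, $E_W$ has a limiting logarithmic distribution, namely the law of $H$. Let $\mathcal N\subset\R$ be a Borel null set. Near any $v$ with $Z(\omega e_v)\ne0$, the map $v\mapsto H(\omega e_v)$ is a diffeomorphism. So for each $\omega$ the set
\[
\{v\in[0,1]:H(\omega e_v)\in\mathcal N,\ Z(\omega e_v)\ne0\}
\]
is null. Fubini's theorem and the invariance of $\PP$ give $\PP(H\in\mathcal N,\ Z\ne0)=0$. By Proposition \ref{nonzero}, $\PP(H\in\mathcal N)=0$.

(ii) The law of $H$ has no atom at $0$, so both claims follow from weak convergence.
\end{proof}

\subsection{Proof of Lemma \ref{fourier}}

Choose $v_0>0$ so small that $k(v)=v^{-2}e^{-\alpha/v}g_1(v)$ on $(0,2v_0]$, with $g_1$ holomorphic on $|v|\le2v_0$. Here $g_1(0)=\alpha g(0)\ne0$. This formula extends $k$ to the punctured disc, and $k(v)\to0$ rapidly as $v\to0$ with $|\arg v|\le3\pi/8$. Let $v_1=v_0e^{-i\pi/4}$, and define
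\[
k_0(z)=\int_0^{v_1}k(v)e^{-izv}\,dv,
\]
the integral being taken along the segment.

Suppose $|\arg z|\le\pi/8$ and put $Y=\sqrt{i\alpha z}$, so that $|\arg Y-\pi/4|\le\pi/16$. Move the path to the ray $v=\alpha y/Y$, $0<y\le v_0|Y|/\alpha$, followed by an arc of $|v|=v_0$. On the arc $\pi/8\le\arg(izv)\le3\pi/8$, so the arc contributes $O(e^{-c|z|})$. By Laplace's method the ray contributes
\[
\frac Y\alpha\int_0^{v_0|Y|/\alpha}g_1\Big(\frac{\alpha y}Y\Big)e^{-Y(y+1/y)}\frac{dy}{y^2}=(1+o(1))\,g(0)\sqrt{\pi Y}\,e^{-2Y},
\]
uniformly as $|z|\to\infty$. Since $\operatorname{Re}Y\asymp\sqrt{|z|}$, this proves the bounds for $k_0$.

For $t>0$, Cauchy's theorem shows that $\widehat k(t)-k_0(t)$ is the integral of $k(v)e^{-itv}$ along the arc from $v_1$ to $v_0$, followed by $[v_0,\infty)$. On this path $|e^{-itv}|\le1$. Moreover $|k^{(j)}(v)|\le C_1^{j+1}j!^{\,s}e^{-|v|/2}$ for some $C_1$, by Cauchy's estimates on the arc and by Definition \ref{adm} (b) on the half-line. Integrate by parts $j=\lfloor(t/eC_1)^{1/s}\rfloor$ times. The only boundary terms come from $v_1$, and their sum is $O(e^{-ct})$. The remaining integral is $\ll(C_1j^s/t)^j\le e^{-j}$. This proves the lemma. \qed

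\section{Bounding weighted zero sums from below}\label{sec3}

In this section we prove Theorem \ref{zerosum}. For $Q:\R\to\C$ of finite support, write $(Q*m)(t)=\sum_\xi Q(\xi)m(t-\xi)$. We first show that the zeros satisfy no linear recurrence.

\begin{lemma}\label{norec}
If $Q$ has finite support and $Q*m$ vanishes on a half-line $(T_0,\infty)$, then $Q=0$.
\end{lemma}

\begin{proof}
Let $\widetilde Q(v)=\sum_\xi Q(\xi)e^{i\xi v}$. For $p\in\mathcal P$, \eqref{landau} gives, as $T\to\infty$,
\[
0=\sum_{T_0<t\le T}(Q*m)(t)p^{it}=\sum_\xi Q(\xi)p^{i\xi}\sum_{T_0-\xi<\gamma\le T-\xi}m(\gamma)p^{i\gamma}=-\frac{T}{2\pi}\frac{\varphi(q)\log p}{\sqrt p}\,\widetilde Q(\log p)+o(T).
\]
Thus $\widetilde Q(\log p)=0$ for all $p\in\mathcal P$, and $\widetilde Q$ has $\gg e^U/U$ zeros in $[0,U]$ for large $U$. By Jensen's formula, a non-zero entire function of exponential type has only $O(U)$ zeros there. Hence $\widetilde Q=0$, and so $Q=0$.
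\end{proof}

Let $\mathcal T$ be the set of $T\ge2$ for which there is \emph{no} non-zero $Q$, with finite support in $[0,T]$, such that $Q*m$ vanishes on $(2T,4T]$.

\begin{lemma}\label{pade}
The set $\mathcal T$ is unbounded.
\end{lemma}

\begin{proof}
The functions $f:[0,\infty)\to\C$ whose support meets each bounded set in a finite set form a commutative ring under convolution. Put $\nu(f)=\min\operatorname{supp}f$ and $\nu(0)=\infty$. Then $\nu(f*g)=\nu(f)+\nu(g)$. So the ring is an integral domain, and $\nu$ extends to its field of fractions. The ring contains the function $m^+$ that equals $m$ on $(0,\infty)$ and vanishes at $0$.

Suppose that no $T\ge T_0$ lies in $\mathcal T$, where $T_0\ge2$. For each such $T$ choose a non-zero $Q_T$, with finite support in $[0,T]$, such that $Q_T*m$ vanishes on $(2T,4T]$. Note that $Q_T*m=Q_T*m^+$ on $(T,\infty)$. Let $P_T$ equal $Q_T*m^+$ on $[0,2T]$ and vanish elsewhere. Then
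\begin{equation}\label{approx}
\nu(Q_T*m^+-P_T)>4T .
\end{equation}
For $T\le T'\le3T/2$ we have
\[
Q_T*P_{T'}-Q_{T'}*P_T=Q_{T'}*(Q_T*m^+-P_T)-Q_T*(Q_{T'}*m^+-P_{T'}).
\]
The left side is supported in $[0,4T]$ and the right side in $(4T,\infty)$, so both vanish. It follows that the fraction $P_T/Q_T$ is the same for all $T\ge T_0$. By \eqref{approx} and $\nu(Q_T)\le T$, we have $\nu(m^+-P_T/Q_T)>3T$. Letting $T\to\infty$ gives $Q_{T_0}*m^+=P_{T_0}$. Thus $Q_{T_0}*m$ vanishes on $(2T_0,\infty)$, contrary to Lemma \ref{norec}.
\end{proof}

We now bound the geometric mean of the zero sums.

\begin{proposition}\label{geomean}
Let $T\in\mathcal T$, and let $B\ge1$ satisfy $\sum_{T\le\gamma\le4T}|\tau m(\gamma)|\le B$ for every automorphism $\tau$. Let $\Psi$ be continuous and non-negative on $[0,1]$ and zero elsewhere. Put
\[
S(\omega,t)=\sum_\gamma m(\gamma)\omega(\gamma)\Psi\Big(\frac{t-\gamma}T\Big),\qquad I(\omega)=\frac1T\int_{2T}^{4T}|S(\omega,t)|^2\,dt .
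\]
Then
\[
\int_G\log I\,d\PP\ge2\int_0^1\log\Psi(y)\,dy-2(d-1)\log B .
\]
\end{proposition}

\begin{proof}
We may assume that $\Psi>0$ on $[0,1]$. The general case follows on adding $\eta>0$ to $\Psi$ on $[0,1]$ and letting $\eta\to0$. Fatou's lemma applies because the integrands on the left are uniformly bounded above.

\emph{Step 1: F\o lner sets.} Let $\Gamma_T\subset\Gamma$ be generated by $1$, $\sqrt2$ and the finitely many $\gamma\in[T,4T]$ with $m(\gamma)\ne0$. It is free of some rank $r\ge2$. Take a basis $\beta_1,\dots,\beta_r$ with $\beta_1>0$, and put
\[
\mathcal F_J=\{j_1\beta_1+\dots+j_r\beta_r:\ j_1,\dots,j_r\in\Z,\ 1\le j_2,\dots,j_r\le J\}.
\]
We shall let $J\to\infty$ with $T$ and $\Psi$ fixed, and implied constants in this proof may depend on $T$ and $\Psi$. Since $\beta_2/\beta_1$ is irrational, Weyl's theorem gives
\begin{equation}\label{weyl}
\frac{\beta_1}{J^{r-1}}\sum_{\xi\in\mathcal F_J}f(\xi)\to\int_\R f
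\end{equation}
for every Riemann integrable $f$ of compact support. For fixed $\gamma\in\Gamma_T$, the sets $\mathcal F_J$ and $\mathcal F_J+\gamma$ differ by $O(J^{r-2})$ cosets of $\beta_1\Z$. Hence they differ by $O(J^{r-2})$ points of $(2T,4T]$.

\emph{Step 2: an integral determinant.} Let $\mathcal C=\mathcal F_J\cap[0,T]$ and $L=|\mathcal C|$, so that $L\sim TJ^{r-1}/\beta_1$. Consider the matrix
\[
A=\big(m(t-\xi)\big)_{t\in(2T,4T],\ \xi\in\mathcal C}.
\]
It has only finitely many non-zero rows, all with $t\in\Gamma_T$, and we delete the other rows. Since $T\in\mathcal T$, its columns are linearly independent. Therefore $\det(A^*A)$ is a non-zero algebraic integer.

Each $\tau$ commutes with complex conjugation, so $\tau\det(A^*A)=\det((\tau A)^*(\tau A))$. The columns of $\tau A$ have length at most $B$, so this number lies in $[0,B^{2L}]$ by Hadamard's inequality. The product of the $d$ conjugates is at least $1$. Hence
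\begin{equation}\label{det}
\det(A^*A)\ge B^{-2(d-1)L}.
\end{equation}

\emph{Step 3: averaging over $G$.} Let $D$ be the diagonal matrix with entries $\Psi(\xi/T)$, $\xi\in\mathcal C$. The matrix $V=DA^*AD$ is positive definite. The unit vectors $x_\omega=L^{-1/2}(\overline{\omega(\xi)})_{\xi\in\mathcal C}$ satisfy $\int_Gx_\omega x_\omega^*\,d\PP=L^{-1}\mathrm{Id}$, by orthogonality of characters. The spectral theorem and the concavity of the logarithm give, as in the Berezin--Lieb inequality,
\[
\frac1L\log\det V=\frac1L\operatorname{tr}\log V=\int_Gx_\omega^*(\log V)x_\omega\,d\PP\le\int_G\log(x_\omega^*Vx_\omega)\,d\PP .
\]
With \eqref{det}, and with $|\cdot|$ denoting Euclidean length, this becomes
\begin{equation}\label{finite}
\int_G\log|ADx_\omega|^2\,d\PP\ge\frac2L\sum_{\xi\in\mathcal C}\log\Psi\Big(\frac\xi T\Big)-2(d-1)\log B .
\end{equation}

\emph{Step 4: the limit.} Writing $\xi=t-\gamma$, we see that the entry of $ADx_\omega$ in row $t$ is
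\[
L^{-1/2}\,\overline{\omega(t)}\sum_{\gamma:\ t-\gamma\in\mathcal F_J}m(\gamma)\omega(\gamma)\Psi\Big(\frac{t-\gamma}T\Big).
\]
Only the finitely many $\gamma\in[T,4T]$ with $m(\gamma)\ne0$ occur. By Step 1, apart from $O(J^{r-2})$ values of $t$, each of the conditions $t-\gamma\in\mathcal F_J$ is equivalent to $t\in\mathcal F_J$. So, uniformly in $\omega$,
\[
|ADx_\omega|^2=\frac1L\sum_{t\in\mathcal F_J\cap(2T,4T]}|S(\omega,t)|^2+O(1/J).
\]
By \eqref{weyl}, this is uniformly bounded and tends to $I(\omega)$ for each $\omega$. By Fatou's lemma, the upper limit of the left side of \eqref{finite} is at most $\int_G\log I\,d\PP$. By \eqref{weyl} again, the right side tends to $2\int_0^1\log\Psi-2(d-1)\log B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{zerosum}]
The set $\mathcal T$ is unbounded by Lemma \ref{pade}. Apply Proposition \ref{geomean} with $\Psi=\Psi_n$. By \eqref{count} we may take $B\ll T\log T$, and $\int_0^1\log\Psi_n=n(\log4-2)\ge-n$.

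Let $P$ be the probability to be estimated. Since $0\le\Psi_n\le1$, we have $I\le2B^2$ everywhere. On the event in question $I\le2\ep^2\le2B^2\ep^2$. Hence
\[
\log(2B^2)-2P\log(1/\ep)\ge-2n-2(d-1)\log B .
\]
This gives $P\log(1/\ep)\le n+d\log B+1\le n+C\log T$.
\end{proof}

\section{Proof of Theorems \ref{races} and \ref{size}}\label{sec4}

\begin{proof}[Proof of Theorem \ref{races}]
For $\Delta=\Delta_7$ we have $\Delta_W(x)=\pi_W(x;q,a)-\pi_W(x;q,b)$. For $i\ne j$ let $H_{ij}$ be the function \eqref{defH} attached to $(a,b)=(a_i,a_j)$. All these functions are defined on the same group $G$. By Proposition \ref{explicit} and \eqref{KW}, the vector
\[
\frac{\varphi(q)\log x}{\sqrt x}\big(\pi_W(x;q,a_i)-\pi_W(x;q,a_j)\big)_{i\ne j}
\]
has as its limiting logarithmic distribution the law of $(H_{ij})_{i\ne j}$. Each ordering corresponds to an open set whose boundary lies in the coordinate hyperplanes. By Theorem \ref{main} these hyperplanes have measure zero. So each ordering has a density, and the set of $x$ with a tie has density zero.
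\end{proof}

\begin{proof}[Proof of Theorem \ref{size}]
For large $x$,
\[
\frac{N(x)}{\delta x}\int_{(1-\delta)x}^x|\Delta(y)|\,dy\ll_\delta\int_0^{-\log(1-\delta)}|E(xe^{-v})|\,dv .
\]
The right side has bounded logarithmic mean by Theorem \ref{known}. By Markov's inequality, the upper bound holds outside a set of upper density $\ep/2$ if $c_2$ is large.

For the lower bound, take a smooth function $g_0$ that equals $1$ near $0$, vanishes for $v\ge\delta$, and satisfies $|g_0^{(j)}|\le C_\delta^{j+1}j!^{3/2}$ for all $j$. Such Gevrey functions exist \cite[Sections 1.3 and 1.4]{Hormander}. Then $K(v)=g_0(v)e^{-1/v}$, $v>0$, defines an admissible $W$. The function $K'$ is supported in $[0,\delta]$ and has integral zero, and $e^{-\delta}\ge1-\delta$. So for large $x$ and every $\kappa\in\R$,
\[
|E_W(x)|=N(x)\Big|\int_0^\delta K'(v)\big(\Delta(xe^{-v})-\kappa\big)dv\Big|\ll_\delta\frac{N(x)}{\delta x}\int_{(1-\delta)x}^x|\Delta(y)-\kappa|\,dy .
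\]
By Theorem \ref{main} (i) there is an $\eta>0$ such that $\{x:|E_W(x)|\le\eta\}$ has density at most $\ep/2$. The lower bound follows.
\end{proof}

\section{Concluding remarks}

Some arithmetic input such as Lemma \ref{norec} cannot be avoided. If the ordinates were the integers, and $k$ had short support, then by Poisson summation $\sum_{j\in\Z}\widehat k(j)e^{ijv}$ would vanish on an interval. Its distribution would have an atom, in spite of the rapid decay of $\widehat k$. On the other hand, Section \ref{sec3} uses only the integrality of $m$, the bound \eqref{count} and Lemma \ref{norec}. It therefore applies to any combination of zero multiplicities with these three properties.

The smoothing enters through \eqref{flat}. The saving $(C/R)^n$ there has to beat the power of $T$ lost in Theorem \ref{zerosum}, so the argument needs at least about $\log T$ derivatives at height $T$. It does not reach the sharp cutoff, or Riesz means of a fixed order. For these, the existence of the logarithmic densities without a hypothesis on the ordinates is left open.

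\end{document}
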